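\documentclass[12pt,oneside]{amsbook}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\A}{\mathbf A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Stab}{Stab}
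\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Number fields of odd degree with elementary abelian $2$-class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every odd degree $n\geq 3$ and every signature, other than that of the complex cubic fields, infinitely many $S_n$-fields have class number congruent to $2$ modulo $4$. We prove the corresponding statement over an arbitrary base field. It follows that every non-trivial elementary abelian $2$-group is the $2$-class group of infinitely many totally real fields of a fixed odd degree. The fields are defined by the characteristic polynomials of self-adjoint matrices $B^*B$, and we bound their class groups by counting the matrices $B$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
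\tableofcontents

\chapter{Introduction}

\section{Main result}
Our main theorem has a classical model among the quadratic fields.

\begin{theorem}[Gauss]
Suppose $q\equiv 5\pmod 8$ is prime. Then the class number of $\Q(\sqrt{-q})$ is congruent to $2$ modulo $4$.
\end{theorem}

The proof has two halves. By genus theory, adjoining $\sqrt{q}$ gives the only unramified quadratic extension, so the $2$-class group is cyclic. The prime above $2$ has order two and is inert in this extension, so it generates the $2$-class group.

For a field of odd degree $n$ there is no genus theory at $2$. Call such a field an $S_n$-field if its normal closure has Galois group $S_n$. The heuristics of Cohen, Lenstra and Martinet \cite{CM}, as amended by Malle \cite{Malle}, predict that every finite abelian $2$-group is the $2$-class group of infinitely many $S_n$-fields of each signature. This is known for the trivial group, by work of Bhargava \cite{Bh} for $n=3$ and of Ho--Shankar--Varma \cite{HSV} for all odd $n$. To our knowledge it was not known for any other group, in any odd degree. The closest result is the recent theorem of Bhargava--Shankar--Siad--Swaminathan \cite{BSSS} that infinitely many totally real cubic fields have a class group of $2$-rank one; it does not determine the order of the $2$-class group. We prove the prediction for $\Z/2\Z$ in every odd degree, leaving out only the complex cubic fields.

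\begin{theorem}\label{thm:main}
Suppose $n\geq 3$ is odd, $r_1+2r_2=n$, and $(r_1,r_2)\neq(1,1)$. Then infinitely many $S_n$-fields of degree $n$ and signature $(r_1,r_2)$ have class number congruent to $2$ modulo $4$.
\end{theorem}

The construction works over any number field, so it can be repeated.

\begin{theorem}\label{thm:elem}
Suppose $r\geq 1$, and $n$ is an odd integer with at least $r$ prime factors, counted with multiplicity. Then infinitely many totally real fields of degree $n$ have $2$-class group isomorphic to $(\Z/2\Z)^r$.
\end{theorem}

For comparison, Yahagi \cite{Yahagi} realizes every finite abelian $2$-group as a $2$-class group, but by means of extensions of $2$-power degree. Constructions that apply in odd degree, such as Nakano's \cite{Nakano}, produce subgroups of the class group and give no upper bound.

\section{Extended introduction}
We now state the relative theorem and describe the steps of its proof.

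\subsection{The relative theorem}
Let $F$ be a number field. A \emph{signature} of degree $n$ over $F$ is a choice, for each archimedean place $v$, of an \'etale $F_v$-algebra of degree $n$. If this algebra is a product of $g_v$ fields, set
\[
u=\sum_{v\mid\infty}(g_v-1).
\]
Thus $u$ is the relative unit rank of an extension $K/F$ with the given signature. For odd $n\geq 3$ one has $u\geq 2$, except when $F=\Q$ and $K$ is complex cubic. Write $\Cl_{K/F}$ for the cokernel of $\Cl_F[2^\infty]\to\Cl_K[2^\infty]$. As $n$ is odd, the norm gives an isomorphism $\Cl_K[2^\infty]\simeq \Cl_F[2^\infty]\times\Cl_{K/F}$.

\begin{theorem}\label{thm:rel}
Fix a number field $F$, an odd integer $n\geq 3$, and a signature with $u\geq 2$. For large $X$, there are $\gg X^{(n-2)/(2n-2)}$ extensions $K/F$ of degree $n$, with this signature and with Galois group $S_n$, whose relative discriminant has norm at most $X$ and which satisfy
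\[
\Cl_K[2^\infty]\simeq \Cl_F[2^\infty]\times \Z/2\Z.
\]
\end{theorem}

Theorem \ref{thm:main} is the case $F=\Q$. For Theorem \ref{thm:elem}, write $n=n_1\cdots n_r$ with all $n_i\geq 3$, and apply Theorem \ref{thm:rel} $r$ times with the totally real signature.

\subsection{An explicit ideal class}
We take $K=F(\theta)$, where $\theta$ is a root of
\begin{equation}\label{eqn:f}
f(t)=t^n+a_1t^{n-1}+\cdots+a_{n-1}t-c^2 .
\end{equation}
Under suitable local conditions, $(\theta)=\fa^2$ and $K(\sqrt\theta)/K$ is unramified. The Artin symbol of $\fa$ in this extension is essentially the Jacobi symbol $\left(\frac{a_{n-1}}{c}\right)$, which is $-1$ half of the time. This replaces the second half of Gauss's argument.

To replace the first half, we prove that the proportion of these fields having any further relative unramified quadratic extension is at most $2^{-u}+\epsilon$. The idea of playing a forced class against an upper bound for the mean size of the $2$-torsion is taken from \cite{BSSS}. There it is applied to cubic fields generated by a unit, and the mean is bounded in \cite{SSS} by counting points on a symmetric variety. Because $c$ varies in \eqref{eqn:f}, our count takes place in a vector space.

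\subsection{Counting matrices}
Unramified quadratic extensions of $K$ give rise to $n\times n$ matrices $B$ for which $B^*B$ has characteristic polynomial $f$, up to the action of $\SO_n\times\SO_n$. The orbits of this representation were described and counted over $\Q$ by A.~N.~Shankar \cite{Sh}, following Bhargava--Gross \cite{BG}, in order to bound Selmer groups of hyperelliptic curves; see also Laga \cite{Laga}. We need the count over an arbitrary number field. We prove it in Chapter \ref{ch:count}, in the adelic language of \cite{Poonen}, by reducing the analysis of the cusp to one piecewise linear inequality.

The same inequality shows that $\cO_F[\theta]$ is rarely non-maximal at a large prime. For this we use the lifting method of Bhargava--Shankar--Wang \cite{BSW}. Oller \cite{Ol1,Ol2} has proved closely related estimates for squarefree discriminants in these families.

The mean number of non-trivial $2$-torsion classes in monogenic fields is twice what the heuristics predict for all fields \cite{BHS,Siad}, and this loss would be fatal when $u=2$. We recover the factor of two by making $\cO_F[\theta]$ non-maximal at one auxiliary prime, in the spirit of the ``sufficiently ramified'' families of \cite{BHS}.

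\chapter{Arithmetic invariant theory}\label{ch:AIT}
This chapter relates matrices to square classes in $F(\theta)$, first over a field and then over local rings. From now on $n=2m+1\geq 3$, and $F$ is a number field of degree $d$ with ring of integers $\cO$. At a finite place $v$, we write $q_v$ for the size of the residue field and $\varpi$ for a uniformizer.

\section{Orbits over a field}
Let $k$ be a field containing $F$. Let $W=k^n$ have the basis $e_1,\ldots,e_n$ and the bilinear form with $(e_i,e_j)=1$ if $i+j=n+1$ and $(e_i,e_j)=0$ otherwise. This form is split, of determinant $(-1)^m$. Set $V=\End(W)$, and write $B^*$ for the adjoint of $B\in V$. The group $G=\SO(W)\times\SO(W)$ acts on $V$ by $(g_1,g_2)\cdot B=g_2Bg_1^{-1}$.

Let $P$ be affine $n$-space, with points $b=(a_1,\ldots,a_{n-1},c)$, and let $f_b$ be the polynomial \eqref{eqn:f}. There is a $G$-invariant map $\pi:V\to P$, where $b=\pi(B)$ is defined by
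\[
f_b(t)=\det(t-B^*B),\qquad c=\det B .
\]
Let $P^\circ$ be the open set where $c\disc(f_b)\neq0$, and put $V^\circ=\pi^{-1}(P^\circ)$.

For $b\in P^\circ(k)$, set $K=K_b=k[t]/(f_b)$ and let $\theta$ be the image of $t$. By Euler's formula, $\tau(\lambda)=\tr_{K/k}(\lambda/f_b'(\theta))$ is the coefficient of $\theta^{n-1}$ in $\lambda$. For $\alpha\in K^\times$, let $W_\alpha$ be $K$ equipped with the form $\tau(\alpha\lambda\lambda')$. Its determinant is $(-1)^mN(\alpha)$. The subspace
\[
U_0=\Span(1,\theta,\ldots,\theta^{m-1})
\]
is totally isotropic in both $W_1$ and $W_\theta$, and $N(\theta)=c^2$. Hence $W_1\simeq W\simeq W_\theta$.

Let $H(b)$ be the kernel of the norm $K^\times/K^{\times2}\to k^\times/k^{\times2}$. Say that $\alpha\in H(b)$ is \emph{admissible} if $W_\alpha\simeq W\simeq W_{\alpha\theta}$. The next two statements are essentially in \cite{BG,Sh}; we include the short proofs.

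\begin{proposition}\label{prop:orbits}
Suppose $b\in P^\circ(k)$. There is a bijection $B\mapsto\alpha_B$ from the $G(k)$-orbits on $\pi^{-1}(b)(k)$ to the admissible classes in $H(b)$, and $\alpha_{B^*}=\alpha_B\theta$. If $K$ is a product of $g$ fields, then the stabilizer of $B$ in $G(k)$ has order $2^{g-1}$.
\end{proposition}
\begin{proof}
Let $\theta$ act on $W$ as $B^*B$. As $f_b$ is separable, $W$ is then free of rank one over $K$. Since $\theta$ is self-adjoint, a generator gives a $K$-linear isometry $\iota_1:W_\alpha\to W$, where $\alpha$ is well-defined up to squares. Comparing determinants shows that $\alpha\in H(b)$. Moreover $\iota_2=B\iota_1$ is an isometry $W_{\alpha\theta}\to W$, which carries $\theta$ to $BB^*$. Thus $\alpha$ is admissible, and $B^*$ has class $\alpha\theta$.

Conversely, given isometries $\iota_1:W_\alpha\to W$ and $\iota_2:W_{\alpha\theta}\to W$, put $B=\iota_2\iota_1^{-1}$. Then $B^*B=\iota_1\theta\iota_1^{-1}$, so $\det B=\pm c$, and changing the sign of $\iota_2$ if necessary gives $\pi(B)=b$. Two such matrices differ by a pair of orthogonal transformations with equal determinants. The pair $(-1,-1)$ acts trivially and $n$ is odd, so they are in the same $G(k)$-orbit.

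Finally, $(g_1,g_2)$ fixes $B$ exactly when $g_1$ commutes with $\theta$ and $g_2=Bg_1B^{-1}$. Such $g_1$ are the elements $\varepsilon\in K$ with $\varepsilon^2=1$ and $N(\varepsilon)=1$.
\end{proof}

Call an $m$-dimensional subspace $U\subseteq W$ \emph{$B$-isotropic} if $U$ and $BU$ are both totally isotropic.

\begin{lemma}\label{lem:isotropic}
Suppose $b=\pi(B)$ and $f_b$ is irreducible. A $B$-isotropic subspace exists if and only if $\alpha_B=1$. In that case there is exactly one, namely $U_B=\iota_1(U_0)$, where $\iota_1:W_1\to W$ is as above.
\end{lemma}
\begin{proof}
We have seen that $\iota_1(U_0)$ is $B$-isotropic when $\alpha_B=1$. Now identify $W$ with $W_\alpha$, and suppose $U$ is $B$-isotropic. Then $\theta U\subseteq U^\perp$, and $U$ has codimension one in $U^\perp$. So for $\lambda\in U$, each of the successive conditions $\theta\lambda\in U,\ \ldots,\ \theta^{m-1}\lambda\in U$ lowers the dimension by at most one. Some $\lambda\neq 0$ satisfies them all, and $U=\lambda U_0$ because $K$ is a field.

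It follows that $\tau(\alpha\lambda^2\theta^j)=0$ for $0\leq j\leq n-2$, so $\alpha\lambda^2\in k^\times$. The norm of this element is a square and $n$ is odd, so $\alpha$ is a square. Taking $\alpha=1$, we get $\lambda^2\in k$. Hence $\lambda\in k$, again because $n$ is odd.
\end{proof}

\section{Thin sets}
We use thin sets in the sense of Serre. The reduction of a thin set misses a fixed positive proportion of the residue classes modulo infinitely many primes \cite[\S3.6]{Serre}. Consequently, if $\Lambda\subseteq F^N$ is a lattice, \emph{a thin subset of $\Lambda$ has closure of measure zero in $\Lambda\otimes\widehat\Z$.} In particular, it has density zero in boxes all of whose sides tend to infinity.

\begin{definition}
A point $b\in P^\circ(F)$ is \emph{general} if $f_b$ has Galois group $S_n$ and $\theta$ is not a square in $K_b$. Suppose $B\in V(F)$ and $\pi(B)$ is general. We call $B$ \emph{generic} if $\alpha_B\notin\{1,\theta\}$, and we let $\cD$ be the set of such $B$ with $\alpha_B=1$.
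\end{definition}

\begin{lemma}\label{lem:thin}
The points that are not general form a thin subset of $P(F)$, and $\cD$ is a thin subset of $V(F)$.
\end{lemma}
\begin{proof}
Over the function field of $P$, the polynomial $f_b$ has group $S_n$. Indeed, it is obtained from the generic monic polynomial by adjoining the square root of minus its constant term, and this is not the discriminant extension. Also $f_b(t^2)$ is irreducible over this function field, being linear in $a_1$ with coprime coefficients. The first claim now follows from Hilbert's irreducibility theorem.

For the second claim, let $Z$ be the variety of pairs $(B,U)$ with $B\in V^\circ$ and $U$ a $B$-isotropic subspace. The variety $Y$ of isotropic $m$-planes is geometrically irreducible of dimension $m(m+1)/2$. The map $(B,U)\mapsto(U,BU)$ makes $Z$ an open subset of a vector bundle of rank $n^2-m(m+1)$ over $Y\times Y$. Thus $Z$ is geometrically irreducible of dimension $n^2$. Over $\overline F$, each $B\in V^\circ$ has the $B$-isotropic subspaces $\iota_1(\varepsilon U_0)$ with $\varepsilon^2=1$, and $\varepsilon\notin U_0$ unless $\varepsilon=\pm1$. So $Z\to V$ is generically finite of degree at least two, and $\cD$ lies in the image of $Z(F)$.
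\end{proof}

\section{Orbits over local rings}
A square class $\alpha$ in an \'etale algebra over a local field is \emph{unramified} if adjoining $\sqrt\alpha$ gives an unramified extension of each factor. At an archimedean place we take this to mean that $\alpha$ is a square.

In this section $v$ is an odd finite place, $b\in P(\cO_v)\cap P^\circ(F_v)$, and $R=\cO_v[\theta]$. Note that $R$ is a self-dual lattice in $W_\alpha$ for every $\alpha\in R^\times$.

\begin{lemma}\label{lem:lattice}
Suppose $B\in V^\circ(F_v)$, and $\Lambda\subseteq W$ is a self-dual lattice stable under $B^*B$. Then there is $g=(g_1,g_2)\in G(F_v)$ with $g_1\Lambda=\cO_v^n$ and $g\cdot B\in V(\cO_v)$.
\end{lemma}
\begin{proof}
The form is integral on $B\Lambda$, so $B\Lambda$ lies in a maximal integral lattice $\Lambda'$. The lattices $\Lambda$ and $\cO_v^n$ are maximal as well. All maximal lattices in $W$ are isometric \cite[91:2]{OM}, and $\mathrm O(W)=\{\pm1\}\times\SO(W)$. So we may choose $g$ with $g_1\Lambda=g_2\Lambda'=\cO_v^n$.
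\end{proof}

\begin{lemma}\label{lem:maximal}
Suppose $R$ is the maximal order.
\begin{enumerate}
\item The class of $\theta$ is unramified. Write $\theta R=\fa_v^2$. If $v(c)>0$, then $a_{n-1}$ is a unit and the Artin symbol of $\fa_v$ in $K(\sqrt\theta)/K$ is $\left(\frac{a_{n-1}}{v}\right)^{v(c)}$.
\item Every unramified $\alpha\in H(b)$ is admissible, and its orbit meets $V(\cO_v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $c$ is a unit, then so is $\theta$. Otherwise, maximality forces $f_b\notin(\varpi,t)^2$, so $a_{n-1}$ is a unit. By Hensel's lemma $K=F_v\times K'$ and $\theta=(\theta_0,\theta')$, with $v(\theta_0)>0$ and $\theta'$ a unit. The equation $f_b(\theta_0)=0$ gives $\theta_0\in c^2a_{n-1}^{-1}(1+\varpi\cO_v)$, which proves (1).

For (2), both $\alpha$ and $\alpha\theta$ are represented by units of $R$. So $W_\alpha$ and $W_{\alpha\theta}$ contain self-dual lattices. Such spaces are classified by dimension and determinant, so both are isometric to $W$. Now apply Lemma \ref{lem:lattice} to $\iota_1(R)$.
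\end{proof}

When $R$ is not maximal, $W_1$ contains a second self-dual $R$-lattice. This is our version of the lift in \cite{BSW}.

\begin{lemma}\label{lem:neighbor}
Suppose $R$ is not maximal. Then $W_1$ contains a self-dual $R$-stable lattice $\Lambda$ such that $U_0\cap\Lambda$ is a proper sublattice of $U_0\cap R$.
\end{lemma}
\begin{proof}
Let $\fm=(\varpi,h(\theta))$ be a non-invertible maximal ideal, where $h$ is monic and irreducible modulo $\varpi$. Then $h^2$ divides $f_b$ modulo $\varpi$, so $\deg h\leq m$. The dual lattice of $\fm$ is $R'=\{\lambda:\lambda\fm\subseteq R\}$, and $\fm R'=\fm$ because $\fm$ is not invertible. Thus $R'/\fm$ is a plane over the field $R/\fm$. The perfect pairing on it induced by $\varpi\tau$ is the trace of a non-degenerate symmetric $R/\fm$-bilinear form. The line $R/\fm$ is isotropic, so there is exactly one other isotropic line. Its preimage $\Lambda$ is self-dual and $R$-stable, and $\Lambda\cap R=\fm$.

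Suppose $\lambda\in U_0\cap R'$. Then $\varpi\lambda=p(\theta)$ with $p\in\cO_v[t]$ of degree less than $m$. Since $h(\theta)\lambda\in R$, the polynomial $hp$ is divisible by $f_b$ modulo $\varpi$. Its degree is less than $n$, so $p\equiv0$ and $\lambda\in R$. Hence $U_0\cap\Lambda=U_0\cap\fm$, which does not contain $1$.
\end{proof}

The last lemma of this chapter will be applied at the auxiliary prime.

\begin{lemma}\label{lem:aux}
Suppose $K=F_v\times F_v\times K'$, with $K'$ the unramified field of degree $n-2$. Suppose $\theta=(\theta_1,\theta_2,\theta')$ is the square of a unit, that $v(\theta_1-\theta_2)=1$, and that the residue of $\theta'$ generates the residue field of $K'$ and differs from the residue of $\theta_1$. Then exactly two of the four unramified classes in $H(b)$ are admissible.
\end{lemma}
\begin{proof}
The unramified classes in $H(b)$ are triples of units $(\alpha_1,\alpha_2,\alpha')$, where the square classes of $\alpha_1,\alpha_2$ are arbitrary and determine that of $\alpha'$. The elements $f_b'(\theta_1)$ and $-f_b'(\theta_2)$ have valuation one and the same square class, while $f_b'(\theta')$ is a unit. So $W_\alpha\simeq W_{\alpha\theta}$ is the orthogonal sum of a unimodular form and a uniformizer times $\langle\alpha_1,-\alpha_2\rangle$. By Springer's theorem on residue forms, it is isometric to $W$ exactly when $\alpha_1\alpha_2$ is a square.
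\end{proof}

\chapter{Counting orbits}\label{ch:count}
Here we prove two estimates. Theorem \ref{thm:count} bounds the number of generic orbits, and Theorem \ref{thm:tail} bounds the number of orders $\cO[\theta]$ that are non-maximal at a large prime.

\section{Measures and conventions}
Let $\A$ be the adele ring of $F$. Choose Haar measures on the $F_v$ so that every $\cO_v$, and also $\A/F$, has volume one. These give measures on $V(F_v)$ and $P(F_v)$, and, by means of an invariant top form defined over $F$, on $G(F_v)$. The product $\prod_{v\nmid\infty}\vol G(\cO_v)$ converges absolutely. As $\SO_n$ has Tamagawa number two \cite{Weil}, the volume of $G(\A)/G(F)$ is $4$.

For a function $\phi$ on $V(F_v)$, put $\Orb(\phi,B)=\int_{G(F_v)}\phi(g\cdot B)\,dg$. We use the same notation over $\A$.

\begin{lemma}\label{lem:jacobian}
The map $\pi$ is smooth on $V^\circ$. There is $J\in F^\times$ such that, for every place $v$ and every measurable $\phi\geq0$,
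\[
\int_{V(F_v)}\phi=|J|_v\int_{P^\circ(F_v)}\ \sum_{B\in G(F_v)\backslash\pi^{-1}(b)}\frac{\Orb(\phi,B)}{|\Stab_{G(F_v)}(B)|}\,db .
\]
\end{lemma}
\begin{proof}
Work over $\overline F$, in an orthonormal basis of $W$. By Proposition \ref{prop:orbits}, each fiber of $\pi$ in $V^\circ$ is a single orbit, and so contains a diagonal matrix $B$, say with entries $z_i$. The derivative $(\xi_1,\xi_2)\mapsto\xi_2B-B\xi_1$ of the action maps the Lie algebra of $G$ to the off-diagonal matrices, with determinant $\pm\prod_{i<j}(z_i^2-z_j^2)$. The Jacobian of $\pi$ on the diagonal matrices is $\pm2^{n-1}$ times the same product. So $\pi$ is smooth on $V^\circ$, and the ratio of the volume forms $dB$ and $dg\wedge db$ is a non-zero constant $J$. It lies in $F$ because the forms are defined over $F$. Integration along the fibers gives the formula.
\end{proof}

A \emph{test function} is a continuous, compactly supported function $\phi\geq0$ on $V(\A)$. For real $T\geq1$, put $\phi_T(B)=\phi(T^{-1}B)$, where $T$ acts at the archimedean places only. Comparison with a Riemann sum gives, for each $g\in G(\A)$,
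\begin{equation}\label{eqn:riemann}
\lim_{T\to\infty}T^{-dn^2}\sum_{B\in V(F)}\phi_T(g\cdot B)=\int_{V(\A)}\phi .
\end{equation}

\section{The cusp}
Let $\mathcal C$ be the cone of $(x,y)\in\R^m\times\R^m$ with $x_1\geq\cdots\geq x_m\geq0$ and $y_1\geq\cdots\geq y_m\geq0$. Extend $x$ to a non-increasing sequence of length $n$ by $x_{m+1}=0$ and $x_{n+1-i}=-x_i$, and do the same for $y$. Let $a(x,y)\in G(\A)$ be the element that is trivial at the finite places and whose two components at each archimedean place send $e_i$ to $\exp(-x_i)e_i$ and $\exp(-y_i)e_i$. Put
\[
s_i=x_i+y_i,\qquad \rho=\sum_{i=1}^m(n-2i)s_i .
\]
We use reduction theory \cite{Godement} in the following form. There are a compact set $C\subseteq G(\A)$, a fundamental domain $\mathfrak S$ for $G(\A)/G(F)$, and a measurable map $g\mapsto(x,y)$ from $\mathfrak S$ to $\mathcal C$, such that $g\in C\,a(x,y)$ and the image of Haar measure is $\ll \exp(-d\rho)\,dx\,dy$.

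Let $E_i=\Span(e_1,\ldots,e_i)$, so that $E_i^\perp=E_{n-i}$. Write $z_+=\max(z,0)$, and for $L>0$ define
\[
D=\rho-\sum_{i,j=1}^n(x_i+y_j-L)_+ .
\]

\begin{lemma}\label{lem:box}
Let $\phi$ be a test function. There is $c_0>0$ such that the following hold for $T\geq1$, $L=\log T+c_0$, and $g\in\mathfrak S$.
\begin{enumerate}
\item One has $\sum_{B\in V(F)}\phi_T(g\cdot B)\ll T^{dn^2}\exp(d\rho-dD)$.
\item Suppose $B\in V(F)$, $\phi_T(g\cdot B)\neq0$, and $\pi(B)$ is general. Then
\begin{align}
|x_i-y_i|&\leq L &&(1\leq i\leq m),\label{eqn:c1}\\
\min(x_i-y_{i+1},\,y_i-x_{i+1})&\leq L &&(1\leq i<m).\label{eqn:c2}
\end{align}
Moreover, if $x_m>L$ then $\alpha_B=1$ and $U_B=E_m$, and if $y_m>L$ then $\alpha_B=\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\phi_T(g\cdot B)\neq0$, then $T^{-1}a(x,y)\cdot B$ lies in a fixed compact set. So $(Be_i,e_j)$ lies in a fixed fractional ideal, and all its conjugates are $O(T\exp(-x_i-y_j))$. Choose $c_0$ so that this forces $(Be_i,e_j)=0$ whenever $x_i+y_j>L$. The number of possible $B$ is
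\[
\ll\prod_{i,j}\exp\big(d(L-x_i-y_j)_+\big).
\]
Since $z_+=z+(-z)_+$ and $\sum_{i,j}(L-x_i-y_j)=n^2L$, this gives (1).

For (2), observe that $x_i+y_j>L$ implies $BE_i\subseteq E_{n-j}$ and $B^*E_j\subseteq E_{n-i}$. If \eqref{eqn:c1} fails, then $B$ or $B^*$ maps $E_i$ into $E_{i-1}$, so $\det B=0$. If \eqref{eqn:c2} fails, then $B$ and $B^*$ both preserve $E_i$, so the characteristic polynomial of $B^*B$ is reducible. If $x_m>L$, then $E_m$ is $B$-isotropic, and if $y_m>L$, it is $B^*$-isotropic. Now use Lemma \ref{lem:isotropic}.
\end{proof}

Both estimates of this chapter rest on the next inequality. Let $p_0\in\mathcal C$ be the point with $x_i=2(m+1-i)$ and $y_i=x_i-1$, and let $\|\cdot\|$ be the $\ell^1$-norm on $\R^{2m}$.

\begin{proposition}\label{prop:cusp}
There is $\delta>0$, depending only on $n$, with the following property. Suppose $(x,y)\in\mathcal C$ satisfies \eqref{eqn:c1}, \eqref{eqn:c2} and $y_m\leq L$.
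\begin{enumerate}
\item If $x_m\leq L$, then $D\geq\delta s_1$.
\item If $x_m\geq L$, then $D\geq\delta\,\|(x,y)-Lp_0\|$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\mu(z)=\min(z,L)$, so that $(z-L)_+=z-\mu(z)$. By \eqref{eqn:c1}, only the pairs with $i+j\leq n$ contribute to the sum defining $D$. The values of $x_i+y_j$ on these pairs are
\[
s_i,\ x_i,\ y_i\quad(i\leq m)\qquad\text{and}\qquad x_i\pm y_j,\ y_i\pm x_j\quad(i<j\leq m).
\]
Their sum is $\rho+\sum_{i\leq m}s_i$. Writing $s_i=s_m+\sum_{i<j\leq m}(s_{j-1}-s_j)$, we obtain
\begin{equation}\label{eqn:D}
D=\sum_{i=1}^m\big(\mu(s_i)+\mu(x_i)+\mu(y_i)-s_m\big)+\sum_{i<j\leq m}\Delta_{ij},
\end{equation}
where
\[
\Delta_{ij}=\mu(x_i+y_j)+\mu(y_i+x_j)+\mu(x_i-y_j)+\mu(y_i-x_j)-(s_{j-1}-s_j).
\]

We claim that $\Delta_{ij}\geq0$. As $\mu$ is non-decreasing, it suffices to treat $i=j-1$. Put $z=x_i-y_j$ and $z'=y_i-x_j$. Then $z+z'=s_i-s_j$, so
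\begin{equation}\label{eqn:Delta}
\Delta_{ij}=\mu(x_i+y_j)+\mu(y_i+x_j)-(z-L)_+-(z'-L)_+ .
\end{equation}
The claim is clear if $z,z'\leq L$. Conditions \eqref{eqn:c1} and \eqref{eqn:c2} are symmetric in $x$ and $y$, so we may suppose $z>L$, and then $z'\leq L$. By \eqref{eqn:c1},
\begin{equation}\label{eqn:3L}
z=(x_i-y_i)+z'+(x_j-y_j)\leq3L ,
\end{equation}
and also $z-L\leq x_i-L\leq y_i$. Hence $z-L\leq L+\mu(y_i+x_j)$. Since $x_i+y_j\geq z>L$, the claim follows. We have also shown that $s_{j-1}-s_j\leq4L$ in all cases.

Suppose $x_m\leq L$. Then $\mu(x_i)+\mu(y_i)\geq s_m$ for every $i\leq m$, so $D\geq\mu(s_1)$. As $s_1\leq4mL$, we get $D\geq s_1/4m$. This proves (1).

Suppose $x_m\geq L$. Each term of the first sum in \eqref{eqn:D} is at least $2L-x_m$, and $x_m\leq y_m+L\leq2L$. So $D\geq0$. We show that $D=0$ only at $Lp_0$. If $D=0$, then $x_m=2L$, $y_m=L$, and every $\Delta_{ij}$ vanishes. Assume inductively that $x_j-y_j=L$, and let $i=j-1$. The equality in \eqref{eqn:3L} gives $z\geq z'$, so $z'\leq L$ by \eqref{eqn:c2}. The first two terms of \eqref{eqn:Delta} both equal $L$, so $z=3L$. By \eqref{eqn:3L} this forces $x_i-y_i=L$, and $x_i=y_j+3L=x_j+2L$. Thus $(x,y)=Lp_0$.

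Finally, $D$ is homogeneous of degree one in $(x,y,L)$, so we may take $L=1$. The region in (2) is then a finite union of compact polytopes, on each of which $D$ is affine. For small $\delta$, the inequality in (2) holds at all of their vertices, and therefore everywhere by the convexity of the norm.
\end{proof}

\section{Generic orbits}

\begin{theorem}\label{thm:count}
For every test function $\phi$,
\[
\limsup_{T\to\infty}\ T^{-dn^2}\sum_{B}\Orb(\phi_T,B)\leq4\int_{V(\A)}\phi ,
\]
where $B$ runs over representatives of the generic $G(F)$-orbits in $V(F)$.
\end{theorem}
\begin{proof}
A generic element has trivial stabilizer in $G(F)$. So the expression under the limit superior is
\[
\int_{\mathfrak S}T^{-dn^2}\sum_{B\ \text{generic}}\phi_T(g\cdot B)\,dg .
\]
By Lemma \ref{lem:box}, the integrand vanishes unless $(x,y)$ is as in Proposition \ref{prop:cusp}(1). It is therefore $\ll\exp(d\rho-d\delta s_1)$. This bound is independent of $T$ and integrable over $\mathfrak S$. The theorem follows from \eqref{eqn:riemann} and the reverse Fatou lemma, since $\vol(\mathfrak S)=4$.
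\end{proof}

\section{Non-maximal orders}
Let $S$ be a finite set of places containing the archimedean and dyadic ones, and for $v\in S$ let $\Omega_v\subseteq P^\circ(F_v)$ be compact. Put $T\cdot b=(T^2a_1,\ldots,T^{2n-2}a_{n-1},T^nc)$, so that $\pi(TB)=T\cdot\pi(B)$. Note that these exponents sum to $n^2$. Define
\[
\cF(T)=\{b\in P(\cO):\ b\in T\cdot\Omega_v\text{ for }v\mid\infty,\ \ b\in\Omega_v\text{ for finite }v\in S\}.
\]

\begin{theorem}\label{thm:tail}
Let $N(T,M)$ be the number of general $b\in\cF(T)$ such that $\cO_v[\theta]$ is non-maximal for some $v\notin S$ with $q_v>M$. Then
\[
\limsup_{T\to\infty}\ T^{-dn^2}N(T,M)\ll M^{-\delta/2}.
\]
\end{theorem}
\begin{proof}
For a subspace $U\subseteq F^n$ with basis $w_1,\ldots,w_m$, and for $g=(g_1,g_2)\in G(\A)$, define the height
\[
\mathcal H(U,g)=\prod_v\|g_{1,v}(w_1\wedge\cdots\wedge w_m)\|_v .
\]
Here $\|\cdot\|_v$ is the maximum of the normalized absolute values of the coordinates. The height does not depend on the basis. It changes by a bounded factor when $g$ is multiplied on the left by an element of a compact set.

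Let $b$ be counted by $N(T,M)$, on account of the place $v_0$. Choose $B=\iota_2\iota_1^{-1}\in\cD$ above $b$, where $\iota_1:W_1\to W$ and $\iota_2:W_\theta\to W$ are isometries over $F$. Any isometries $\kappa_1,\kappa_2$ between the same spaces over $F_v$ determine an element $g_v=(\pm\kappa_1\iota_1^{-1},\pm\kappa_2\iota_2^{-1})$ of $G(F_v)$. Then $g_v\cdot B=\pm\kappa_2\kappa_1^{-1}$, and the factor of $\mathcal H(U_B,g)$ at $v$ is
\[
\mathcal H_v=\|\kappa_1(1)\wedge\cdots\wedge\kappa_1(\theta^{m-1})\|_v .
\]
We choose $g=(g_v)\in G(\A)$ as follows.

Suppose $v\in S$ is finite. As $b$ ranges over $\Omega_v$, the Gram matrices of $W_1$ and $W_\theta$ in the power basis stay in a compact subset of one open $\GL_n(F_v)$-orbit. So $\kappa_1$ and $\kappa_2$ can be chosen with matrices in a fixed compact subset of $\GL_n(F_v)$. Then $g_v\cdot B$ is bounded and $\mathcal H_v\gg1$.

Suppose $v$ is archimedean. Write $b=T\cdot b'$ and $\theta=T^2\theta'$, and choose $\kappa_1',\kappa_2'$ for $b'$ as in the previous paragraph. Take $\kappa_1=T^{-2m}\kappa_1'$ and $\kappa_2=T^{1-2m}\kappa_2'$. Then $T^{-1}g_v\cdot B$ is bounded and $\mathcal H_v\gg|T|_v^{-m(m+1)}$.

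Suppose $v\notin S$. Apply Lemma \ref{lem:lattice} to $\iota_1(\Lambda)$, where $\Lambda=\cO_v[\theta]$ if $v\neq v_0$, and $\Lambda$ is the lattice of Lemma \ref{lem:neighbor} if $v=v_0$. For almost all $v$ we can take $g_v=1$. Then $g_v\cdot B\in V(\cO_v)$, and $\mathcal H_v=[U_0\cap\cO_v[\theta]:U_0\cap\Lambda]$. This index is $1$ for $v\neq v_0$, and exceeds $M$ for $v=v_0$.

Fix a compact neighborhood $\mathcal U$ of $1$ in $G(\A)$. By the above, there are a test function $\phi$ and a constant $c_1>0$, independent of $b$, $T$ and $M$, such that every $g'\in\mathcal Ug$ satisfies $\phi_T(g'\cdot B)\geq1$ and
\begin{equation}\label{eqn:height}
\mathcal H(U_B,g')\geq c_1MT^{-dm(m+1)} .
\end{equation}
Summing over $b$ and unfolding, we find
\[
T^{-dn^2}N(T,M)\ll\int_{\mathfrak S}T^{-dn^2}\sum_{B\in\cD,\ \eqref{eqn:height}}\phi_T(g'\cdot B)\,dg' .
\]
Because $\theta$ is not a square, Lemma \ref{lem:box} shows that \eqref{eqn:c1}, \eqref{eqn:c2} and $y_m\leq L$ hold wherever the integrand is non-zero.

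On the region $x_m\leq L$, the integrand is dominated as in the proof of Theorem \ref{thm:count}. It tends to zero for each fixed $g'$, since $\cD$ is thin. So this region contributes $o(1)$.

On the region $x_m>L$ we have $U_B=E_m$, so $\mathcal H(U_B,g')\ll\exp(-d\sum_{i\leq m}x_i)$. Hence \eqref{eqn:height} gives
\[
\sum_{i\leq m}x_i\leq m(m+1)L-\frac{\log M}{d}+O(1).
\]
At the point $Lp_0$ the left side equals $m(m+1)L$. So $\xi=(x,y)-Lp_0$ satisfies $d\|\xi\|\geq\log M-O(1)$. By Lemma \ref{lem:box}(1) and Proposition \ref{prop:cusp}(2), this region contributes
\[
\ll\int_{d\|\xi\|\geq\log M-O(1)}\exp(-d\delta\|\xi\|)\,d\xi\ll M^{-\delta/2}.\qedhere
\]
\end{proof}

\chapter{Class groups}
We now choose the local conditions and deduce Theorem \ref{thm:rel}. Fix a signature of degree $n$ over $F$, and a small $\epsilon>0$.

\section{The family}
The polynomial $\disc(f_b)$ on $P$ is squarefree. Indeed, the generic discriminant is irreducible, the map $b\mapsto f_b$ is \'etale where $c\neq0$, and $c$ does not divide $\disc(f_b)$. So the set of $b\in P(\cO_v)$ with $\varpi^2\mid\disc(f_b)$ has measure $\nu_v=O(q_v^{-2})$. Outside this set, $\cO_v[\theta]$ is maximal.

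Fix an odd place $w$ with $q_w\geq5$. Choose a finite set $S$ containing $w$ and the archimedean and dyadic places, so large that $J$ is a unit outside $S$ and
\[
\sum_{v\notin S}\nu_v<\epsilon,\qquad\prod_{v\notin S}\vol G(\cO_v)^{-1}<1+\epsilon .
\]
For each $v\in S$, choose an \'etale $F_v$-algebra of degree $n$ and an invertible element $\lambda$ of it, integral if $v$ is finite, such that $\theta=\lambda^2$ generates the algebra. We do this as follows.
\begin{enumerate}
\item If $v$ is archimedean, take the algebra prescribed by the signature.
\item If $v\neq w$ is finite, take a field.
\item If $v=w$, take the algebra and $\theta$ as in Lemma \ref{lem:aux}. For instance, let $\theta_1=1$ and $\theta_2=1+\varpi$, and let $\theta'$ lift the square of a generator of the multiplicative group of the residue field of $K'$.
\end{enumerate}
The characteristic polynomial of $\lambda^2$, together with $c=N(\lambda)$, gives a point $b_v\in P^\circ(F_v)$. The map $\lambda\mapsto b_v$ has non-zero Jacobian, by the computation in Lemma \ref{lem:jacobian}. So all points near $b_v$ arise in the same way. Let $\Omega_v$ be a small closed ball about $b_v$, contained in $P(\cO_v)$ if $v$ is finite. Then
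\[
|\cF(T)|\sim\omega\,T^{dn^2},\qquad\omega=\prod_{v\in S}\vol(\Omega_v),
\]
and $\cF(T)$ equidistributes modulo every ideal prime to $S$. All densities below are taken in $\cF(T)$ as $T\to\infty$.

Call $b\in\cF(T)$ \emph{good} if it is general and $\cO_v[\theta]$ is maximal for every $v\notin S$.

\begin{lemma}\label{lem:good}
The good points have lower density at least $1-\epsilon$.
\end{lemma}
\begin{proof}
The points that are not general have density zero, by Lemma \ref{lem:thin}. The places $v\notin S$ with $q_v\leq M$ remove a set of density at most $\sum_{v\notin S}\nu_v$. The remaining places remove a set of upper density $O(M^{-\delta/2})$, by Theorem \ref{thm:tail}. Now let $M\to\infty$.
\end{proof}

\section{The $2$-rank}
Suppose $b$ is good, and write $K=K_b$. Let $\Sigma(b)\subseteq H(b)$ be the group of classes that are unramified at every place. If $\chi_\alpha$ is the quadratic idele class character attached to $\alpha\in K^\times$, then its restriction to the ideles of $F$ is attached to $N(\alpha)$. So class field theory gives
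\[
\Sigma(b)\simeq\mathrm{Hom}(\Cl_{K/F},\{\pm1\}).
\]
The element $\theta$ is a square at the places in $S$ and is unramified at the others, by Lemma \ref{lem:maximal}. It is therefore a non-trivial element of $\Sigma(b)$.

\begin{lemma}\label{lem:adm}
Every $\alpha\in\Sigma(b)$ is admissible.
\end{lemma}
\begin{proof}
As $\alpha\theta$ is also in $\Sigma(b)$, it suffices to prove $W_\alpha\simeq W$. This holds at $v\notin S$ by Lemma \ref{lem:maximal}. At $v\in S\setminus\{w\}$, the class $\alpha$ is trivial. For archimedean $v$ this is the definition. For finite $v$, the field $K\otimes F_v$ has odd degree, so its non-trivial unramified class comes from $F_v$ and has non-square norm.

Thus $W_\alpha$ and $W$ have the same determinant and are isometric at every place other than $w$. By Hilbert reciprocity their Hasse invariants agree at $w$ also, and the Hasse--Minkowski theorem finishes the proof.
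\end{proof}

By Lemma \ref{lem:aux}, half of the unramified classes at $w$ therefore never occur globally. This saves a factor of two in the next estimate.

\begin{proposition}\label{prop:rank}
The good points $b$ with $|\Sigma(b)|>2$ have upper density at most $(1+\epsilon)^2\,2^{-u}$.
\end{proposition}
\begin{proof}
For $v\in S$, let $V_v$ be the set of $B\in V(F_v)$ with $\pi(B)\in\Omega_v$ and $\alpha_B$ unramified. Let $m_v$ be the sum of $|\Stab_{G(F_v)}(B)|^{-1}$ over the orbits in $V_v$ above a given point of $\Omega_v$. Proposition \ref{prop:orbits}, Lemma \ref{lem:aux} and the proof of Lemma \ref{lem:adm} give
\[
m_v=2^{1-g_v}\ \ (v\mid\infty),\qquad m_v=1\ \ (v\neq w\text{ finite}),\qquad m_w=\tfrac24 .
\]
Hence $\prod_{v\in S}m_v=2^{-u-1}$.

We next construct a test function. For finite $v\in S$ put $\Omega_v'=\Omega_v$. For archimedean $v$, let $\Omega_v'$ be an open ball slightly larger than $\Omega_v$, so that $\prod_{v\in S}\vol(\Omega_v')\leq(1+\epsilon)\omega$. Define $V_v'$ from $\Omega_v'$ as $V_v$ was defined from $\Omega_v$. The map $\pi$ has a local section through each point of $V^\circ(F_v)$, and the class $\alpha_B$ is locally constant along it. So $V_v'$ is open, and a compact subset of $V_v'$ meets every orbit in $V_v$.

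Choose a continuous $\psi_v\geq0$, compactly supported in $V_v'$ and positive on this compact subset. The orbits in $V^\circ$ are closed and have finite stabilizers, so the action on $V^\circ(F_v)$ is proper and $\Orb(\psi_v,\cdot)$ is continuous there. It has a lower bound $\eta_v>0$ on $V_v$. Set
\[
\phi_v=\frac{\psi_v}{\max(\Orb(\psi_v,\cdot),\eta_v)} .
\]
Then $\Orb(\phi_v,\cdot)$ equals $1$ on $V_v$, is at most $1$ on $V_v'$, and vanishes elsewhere. By Lemma \ref{lem:jacobian}, $\int\phi_v\leq|J|_v\,m_v\vol(\Omega_v')$. For $v\notin S$, let $\phi_v$ be the characteristic function of $V(\cO_v)$ divided by $\vol G(\cO_v)$. As $\prod_{v\in S}|J|_v=1$, the test function $\phi=\prod_v\phi_v$ satisfies
\[
\int_{V(\A)}\phi\leq(1+\epsilon)^2\,2^{-u-1}\omega .
\]

Now let $b\in\cF(T)$ be good and $\alpha\in\Sigma(b)\setminus\{1,\theta\}$. By Lemma \ref{lem:adm} and Proposition \ref{prop:orbits}, the pair $(b,\alpha)$ determines a generic orbit $G(F)\cdot B$, and distinct pairs give distinct orbits. We have $B\in V_v$ at the finite places of $S$, and $T^{-1}B\in V_v$ at the archimedean places. At $v\notin S$, the orbit of $B$ meets $V(\cO_v)$ by Lemma \ref{lem:maximal}. Thus $\Orb(\phi_T,B)\geq1$, and Theorem \ref{thm:count} gives
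\[
\limsup_{T\to\infty}\frac1{|\cF(T)|}\sum_{b\text{ good}}\big(|\Sigma(b)|-2\big)\leq(1+\epsilon)^2\,2^{1-u}.
\]
Each non-zero term on the left is at least $2$, and the proposition follows.
\end{proof}

\section{The order of the $2$-class group}
For $b\in\cF(T)$, define the Jacobi symbol
\[
j(b)=\prod_{v\notin S,\ v\mid c}\left(\frac{a_{n-1}}{v}\right)^{v(c)}\in\{0,\pm1\}.
\]
If $b$ is good, then $(\theta)=\fa^2$ for an ideal $\fa$ of $K$. The primes above $S$ split in $K(\sqrt\theta)$, so Lemma \ref{lem:maximal} gives
\begin{equation}\label{eqn:artin}
\chi_\theta(\fa)=j(b).
\end{equation}

\begin{lemma}\label{lem:jacobi}
One has $\sum_{b\in\cF(T)}j(b)=o(T^{dn^2})$.
\end{lemma}
\begin{proof}
The elements $c$ whose valuations outside $S$ are all even lie in finitely many square classes. The corresponding points $b$ form a thin set, which we discard. Fix any other $c$, fix $a_1,\ldots,a_{n-2}$, and sum over $a=a_{n-1}$.

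As a function of $a$, the symbol $j(b)$ is a non-trivial character modulo the prime-to-$S$ part of $(c)$. The conditions at the finite places of $S$ depend on $a$ only modulo a fixed ideal $\fn$ supported on $S$. By the Chinese remainder theorem, the sum subject to these conditions vanishes over each complete set of residues modulo $c\fn$.

The lattice $c\fn\subseteq F\otimes\R$ has a fundamental parallelotope of diameter $O(T^n)$, and the archimedean conditions restrict $a$ to a convex set of diameter $O(T^{2n-2})$. Only the translates of the parallelotope that meet the boundary of this set contribute. So the sum over $a$ is $O(T^{d(2n-2)}\,T^{2-n})$. Summing over the other coordinates gives $O(T^{dn^2+2-n})$, which suffices since $n\geq3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rel}]
The symbol $j(b)$ is non-zero at good points. By Lemmas \ref{lem:good} and \ref{lem:jacobi}, the good points with $j(b)=-1$ therefore have lower density at least $\frac12-2\epsilon$. By Proposition \ref{prop:rank}, those which also satisfy $|\Sigma(b)|=2$ have lower density at least
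\[
\tfrac12-2\epsilon-(1+\epsilon)^2\,2^{-u}.
\]
Since $u\geq2$, this is positive for small $\epsilon$.

Let $b$ be such a point. Then $K=K_b$ is an $S_n$-extension of $F$ with the given signature. The group $\Cl_{K/F}$ is cyclic, and $\chi_\theta$ is its only character of order two. By \eqref{eqn:artin} we have $\chi_\theta(\fa)=-1$, so $\fa$ generates $\Cl_{K/F}$. As $\fa^2$ is principal, $\Cl_{K/F}\simeq\Z/2\Z$.

It remains to count the fields. The point $b$ is determined, up to the sign of $c$, by an integer $\theta\in K$ whose conjugates are $O(T^2)$. Two distinct algebraic integers differ by at least $1$ in some complex embedding, so $K$ contains $O(T^{2dn})$ such elements, uniformly in $K$. We thus obtain $\gg T^{dn(n-2)}$ non-isomorphic extensions. Their relative discriminants have norm $O(T^{2dn(n-1)})$, and the theorem follows.
\end{proof}

\begin{remark}
When $u=1$, Lemma \ref{lem:good} and Proposition \ref{prop:rank} still give infinitely many complex cubic fields whose $2$-class group is cyclic and non-trivial. Our estimates do not exclude that $j(b)=1$ for all of them, so we do not determine the order of the group in that case.
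\end{remark}

\end{document}
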